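\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\title{Escape, Interpolation and Representations of Random Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{qu}[thm]{Question}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\maketitle

\begin{abstract}
We determine the dimension of the variety of Zariski-dense representations of a random finitely presented group in a semisimple algebraic group. In characteristic zero the formula was obtained by Becker, Breuillard and Varj\'u under the Generalised Riemann Hypothesis. Our proof is unconditional and works in every characteristic. It combines the escape of random walks from subvarieties with polynomial interpolation. We also show that the dense complex representations are smooth points, and that a random group with at least as many relators as generators has no infinite linear image of bounded degree over any field.
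\end{abstract}

\section{Introduction}

The representations in an algebraic group $G$ of a group with $k$ generators and $r$ relators form a subvariety of $G^k$, cut out locally by $r \dim G$ equations. If the relators are long and random, one expects these equations to be independent, at least near representations with large image. Kozma and Lubotzky \cite{KoLu} studied this question by cutting the variety down one dimension at a time. They showed that a number of relators polynomial in their length suffices to destroy all representations of a given degree whose image has more than two elements. For a fixed number of relators, Becker, Breuillard and Varj\'u \cite{BBV} have announced a precise description of the Zariski-dense complex representations, including the expected formula for the dimension (see \cite{BrGl} for an account). Their theorem assumes the Generalised Riemann Hypothesis (GRH) for number fields.

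The hypothesis enters because dimensions are computed by counting points modulo primes. Expansion \cite{BeBr2} controls the count for primes up to an exponential in the length of the relators, and GRH ensures that every geometric component is visible at primes of that size. In this paper we prove the dimension formula without GRH, by an argument in which the fields of definition of the components play no role.

\subsection{Statement of Results}

Fix $k \geq 2$ and $r \geq 1$. Let $F$ be the free group on $a_1, \ldots, a_k$ and let $\mu_S$ be the uniform measure on $S = \{a_1^{\pm 1}, \ldots, a_k^{\pm 1}\}$. A \emph{random word of length $l$} has as its law either the convolution power $\mu_S^{(l)}$ or the uniform measure $\nu_l$ on reduced words of length $l$. Our results hold in both models. Let $w_1, \ldots, w_r$ be independent random words of length $l$ and set
\[ \Gamma = \langle a_1, \ldots, a_k \mid w_1, \ldots, w_r \rangle. \]
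For an algebraic group $G$ we identify $\Hom(F,G)$ with $G^k$, and write $w(x)$ for the image of $w \in F$ under $x \in G^k$. We call $x$ \emph{dense} if its image is Zariski-dense in $G$. Semisimple groups are understood to be connected and non-trivial.

\begin{thm} \label{dimthm}
Let $G$ be a semisimple group over an algebraically closed field $K$. There exist $C_1, C_2 > 0$, depending only on $k$, $r$ and $\dim G$, such that the following hold with probability at least $1 - C_1 e^{-C_2 l}$.
\begin{itemize}
\item[(i)] If $r \geq k$, then $\Gamma$ has no dense representation in $G$.
\item[(ii)] If $r = k-1$, then $\Gamma$ has finitely many conjugacy classes of dense representations in $G$, and none if $K$ has positive characteristic.
\item[(iii)] Every irreducible component of $\Hom(\Gamma,G)$ which contains a dense representation has dimension exactly $(k-r)\dim G$.
\end{itemize}
\end{thm}

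Over $\mathbb{C}$ we can also describe the local structure, and show that (iii) is not vacuous.

\begin{thm} \label{smooththm}
Let $G$ be a complex semisimple group with Lie algebra $\mathfrak{g}$, and let $r \leq k-1$.
\begin{itemize}
\item[(i)] There exist $C_1, C_2 > 0$ such that, with probability at least $1 - C_1 e^{-C_2 l}$, every dense $\rho : \Gamma \rightarrow G$ is a smooth point of the scheme $\Hom(\Gamma,G)$ and satisfies
\[ \dim H^1(\Gamma, \mathfrak{g}_{\Ad \rho}) = (k-r-1) \dim G. \]
\item[(ii)] The probability that a dense $\rho$ exists tends to $1$ as $l \rightarrow \infty$.
\end{itemize}
\end{thm}

For instance, a random two-generator one-relator group has dense representations in $G$, and all of them are infinitesimally rigid.

Next we consider all representations of bounded degree, over all fields at once.

\begin{thm} \label{finitethm}
Let $d \in \mathbb{N}$ and $r \geq k$. With probability tending to $1$ as $l \rightarrow \infty$, for every field $K$, every homomorphism $\Gamma \rightarrow GL_d(K)$ has finite image.
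\end{thm}

\begin{rmrk}
The threshold $r \geq k$ is sharp, since $\Gamma$ maps onto $\mathbb{Z}$ when $r < k$. Some bound on the degree is necessary: with probability tending to $1$, $\Gamma$ is an infinite small cancellation group, and so is linear over $\mathbb{Z}$ by work of Wise \cite{Wise} and Agol \cite{Agol}. The theorem of \cite{KoLu} has the stronger conclusion that every image has order at most $2$, but takes $(3l)^{7k^2d^4}$ relators. Virtually abelian quotients of $\Gamma$ were studied by Wilkes \cite{Wilkes}.
\end{rmrk}

All three theorems rest on the following statement, which says that a single random word imposes $\dim G$ independent conditions on any family of dense tuples.

\begin{thm} \label{transthm}
Let $G \leq SL_n(K)$ be a semisimple group over an algebraically closed field. There exist $C_1, C_2 > 0$, depending only on $k$, $n$ and $\deg G$, such that for every closed $T \subseteq G^k \times G$ with $\dim T < \dim G$, a random word $w$ of length $l$ satisfies
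\[ \PP\big(\exists (x,h) \in T : x \text{ is dense and } w(x) = h\big) \leq C_1 \deg(T) e^{-C_2 l}. \]
\end{thm}

\subsection{Escape from Subvarieties}

A related escape estimate appears in the approach of Bradford \cite{Brad} to random walks on $SL_2(\mathbb{F}_p[t])$. He converts a spectral gap into exponentially fast escape from subvarieties, at a rate which does not depend on the subvariety. The conversion uses a finite quotient of exponential size and the Schwartz-Zippel bound. Since that bound is linear in the degree, arguments of this kind can tolerate subvarieties of degree $e^{cl}$. By contrast, the entries of a word of length $l$ have degree only $O(l)$, which is the observation behind the girth estimate in \cite{Brad}. We shall exploit the room between these two scales.

We need the rate of escape to be independent of the generators too. This is made possible by the following result from the preprint \cite[Theorem 1.1]{BeBr1}, which is the one deep input to Theorem \ref{transthm}.

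\begin{thm}[Becker-Breuillard] \label{gapthm}
For each $n$ there exists $\epsilon_n > 0$ with the following property. Let $K$ be a field and $G \leq GL_n$ a semisimple $K$-group. Let $\Lambda' \leq \Lambda$ be countable subgroups of $G(K)$, with $\Lambda'$ not Zariski-dense. Let $\Sigma \subseteq \Lambda$ be a finite set generating a Zariski-dense subgroup. Then every unit vector $\phi \in l^2(\Lambda/\Lambda')$ satisfies $\max_{s \in \Sigma} \lVert s\phi - \phi \rVert \geq \epsilon_n$.
\end{thm}

Summing over orbits, if $\Omega$ is any $\Lambda$-set in which no stabiliser is Zariski-dense, then
\begin{equation} \label{gapeq}
\sum_{s \in \Sigma} \lVert s\phi - \phi \rVert^2 \geq \epsilon_n^2 \lVert \phi \rVert^2 \quad \text{for all } \phi \in l^2(\Omega).
\end{equation}

We also record two facts about our models of random words.

\begin{lem} \label{models}
\begin{itemize}
\item[(i)] For each $l \geq 1$ there exists $L \in [l,3l]$ with $\nu_l \leq 12 l \, \mu_S^{(L)}$.
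\item[(ii)] Let $\pi : F \rightarrow Q$ be an epimorphism onto a finite group, and let $q \in Q$. In either model, $\limsup_{l} \PP(\pi(w) = q) \leq 2/\lvert Q \rvert$. If $Q$ is perfect, then $\PP(\pi(w) = q) \rightarrow 1/\lvert Q \rvert$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The reduced length of the walk changes by $\pm 1$ at each step, and increases with probability at least $3/4$. At time $3l$ it has mean at least $3l/2$, so is at least $l$ with probability at least $1/4$. Hence at some time $L \in [l,3l]$ it equals $l$ with probability at least $1/(12l)$. Conditioned on this event, the walk has law $\nu_l$.

(ii) Each law has the form $P_l(\mu_S)$, for polynomials $P_l$ with $\lvert P_l(\pm 1) \rvert = 1$ which tend to $0$ pointwise on $(-1,1)$ (see \cite{ABLS} for $\nu_l$). On $l^2(Q)$ the eigenvalue $1$ of $\mu_S$ is simple. The eigenvalue $-1$, if it occurs, is simple and belongs to a character $Q \rightarrow \{\pm 1\}$.
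\end{proof}

By (i), upper bounds on probabilities pass from the walk to reduced words at the cost of a factor $(12l)^r$. We therefore work with $\mu_S^{(l)}$, except when we appeal to (ii).

\subsection{From Escape to Transversality}

Escape by itself shows only that a random relator lowers the dimension by one. To gain the full codimension, we split the word as $w = v^{-1}u$. A solution of $w(x) = h$ on $T$ is then a common point of two subvarieties of $T \times G$: the graph $A_u$ of $u(x)$ and the graph $B_v$ of $v(x)h$. Their dimensions add up to less than $\dim(T \times G)$, so they are not expected to meet.

If they nevertheless meet often, interpolation produces a hypersurface, of degree a small exponential in $l$, which contains most of the points of intersection. We repeat the argument inside this hypersurface, and continue until nothing is left. Escape, together with an induction on $\dim T$, guarantees that the intersections are still unexpected at each stage.

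The interpolation step is a form of the degree reduction technique of Guth and Katz \cite{GuKa}, which was extended to varieties of higher dimension by Walsh \cite{Walsh}.

\subsection{Further Questions and Structure of the Paper}

The results announced in \cite{BBV} also concern the number of irreducible components. We do not remove GRH from that part of their work.

\begin{qu}
Let $G$ be a simply connected complex semisimple group and let $r \leq k-2$. Can one show unconditionally that, with high probability, the dense representations of $\Gamma$ form an irreducible variety?
\end{qu}

By Theorem \ref{smooththm} it would suffice to prove connectedness. Note also that Theorem \ref{dimthm} concerns one field at a time, although its constants are uniform.

\begin{qu}
For $r < k$, does Theorem \ref{dimthm} (iii) hold with high probability in all characteristics simultaneously?
\end{qu}

In Section \ref{transsection} we prove Theorem \ref{transthm}, for a somewhat larger class of groups. Theorem \ref{dimthm} is deduced in Section \ref{dimsection}, and Theorem \ref{smooththm} in Sections \ref{smoothsection} and \ref{existsection}. The proof of Theorem \ref{finitethm} occupies Sections \ref{allfieldssection} and \ref{solublesection}.

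\section{Transversality of Random Words} \label{transsection}

\subsection{Degrees and Dense Points}

Let $K$ be algebraically closed. The degree of a closed subset of affine space is the sum of the degrees of its irreducible components, and $\dim \emptyset = -\infty$. We write $h_X(D)$ for the dimension of the space of functions on $X$ given by polynomials of degree at most $D$. We use the following standard facts \cite{Heintz}, \cite{HeSc}, \cite{Chardin}.
\begin{itemize}
\item[(D1)] The degrees of $X \cap Y$ and $X \times Y$ are at most $\deg X \deg Y$. The closure of a linear projection of $X$ has degree at most $\deg X$.
\item[(D2)] A subset cut out of $X$ by any number of polynomials of degree at most $D$ has degree at most $D^{\dim X} \deg X$.
\item[(D3)] If $\dim X = t \geq 0$, then $(D+1)^t/t! \leq h_X(D) \leq (D+1)^t \deg X$.
\end{itemize}
We regard $SL_n$ as a closed subset of the space of $n \times n$ matrices. Translations then preserve degrees, and the entries of a word of length $l$ have degree at most $nl$.

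\begin{defn} \label{boundeddefn}
A closed subgroup $H \leq SL_n(K)$ is \emph{$n$-bounded} if $\deg H \leq n$ and one of the following holds:
\begin{itemize}
\item[(a)] The identity component $H^{\circ}$ is semisimple.
\item[(b)] $K$ has characteristic zero and $H \cong G \ltimes V^m$, where $G$ is semisimple and $V$ is a non-trivial irreducible $G$-module.
\end{itemize}
\end{defn}

There are finitely many root data of semisimple groups of a given dimension, and each is realised by a group scheme over $\mathbb{Z}$. Enlarging $n$ does not change degrees. Hence every semisimple group $G$ can be realised as an $n$-bounded group, with $n$ depending only on $\dim G$.

For the rest of Section \ref{transsection}, $H$ is $n$-bounded, $g = \dim H$, and $w$ has law $\mu_S^{(l)}$. The letters $C \geq 1$ and $c > 0$ denote constants depending only on $k$ and $n$, whose values may change from line to line.

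A point of $H^k \times H^j$ is called \emph{dense} if its coordinate in $H^k$ is dense. For a closed subset $X$, we let $X^{\ess}$ be the union of those irreducible components of $X$ which contain a dense point. Fix an algebraically closed extension $K'$ of $K$ of infinite transcendence degree. If $Z$ is an irreducible variety over $K$, a point of $Z(K')$ is \emph{generic} if it lies in no proper closed subset of $Z$ defined over $K$.

\begin{lem} \label{genericdense}
If an irreducible closed set $Z \subseteq H^k \times H^j$ contains a dense point, then its generic points are dense.
\end{lem}

\begin{proof}
Let $f_1, \ldots, f_N \in K[H]$ be linearly independent. There exist words $u_1, \ldots, u_N$ such that $\det(f_i(u_{i'}(x)))$ is non-zero at the given dense point. It is then non-zero at a generic point. So no non-trivial $K'$-linear combination of the $f_i$ vanishes on the group generated by a generic point.
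\end{proof}

\begin{lem} \label{affinesubgroups}
In case (b), let $L \lneq H$ be a closed subgroup projecting onto $G$. Then there are scalars $\alpha_1, \ldots, \alpha_m$, not all zero, such that $L$ fixes a point of $V$ under the affine action
\[ (\gamma, v_1, \ldots, v_m) \cdot y = \gamma y + \textstyle\sum_i \alpha_i v_i. \]
\end{lem}

\begin{proof}
The group $L \cap V^m$ is a proper $G$-submodule. By complete reducibility and Schur's Lemma, it is killed by a non-zero map $(v_i) \mapsto \sum \alpha_i v_i$. The resulting image of $L$ in $G \ltimes V$ is a closed complement to $V$. It is therefore conjugate to $G$, which fixes the origin.
\end{proof}

\subsection{Uniform Escape}

For semisimple $H$, the two results of this section are due to Becker and Breuillard \cite[Theorem 1.3]{BeBr1}. We give proofs which cover the other groups of Definition \ref{boundeddefn}.

\begin{lem} \label{subgroupescape}
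Let $x \in H^k$ be dense and let $L \leq H$ be closed, with $\dim L < g$. Then $\PP(w(x) \in hL) \leq e^{-cl}$ for all $h \in H$.
\end{lem}

\begin{proof}
For an $F$-set $\Omega$, the operator $\mu_S$ on $l^2(\Omega)$ is self-adjoint and preserves positivity. Its norm is therefore the supremum of
\[ 1 - \frac{1}{2\lvert S \rvert} \sum_{s \in S} \lVert s\phi - \phi \rVert^2 \]
over non-negative unit vectors $\phi$. Suppose that $\Omega$ is the $F$-orbit of a point fixed by $L$ in some $H$-set. It then suffices to show that $\eta = \max_{s \in S} \lVert s\phi - \phi \rVert$ is at least $c$ for all such $\phi$.

In case (a), let $\Omega$ be the orbit of the identity coset in $H/L$. The preimage of $H^{\circ}$ in $F$ has index at most $n$, so is generated by at most $kn$ words of length at most $2n$. Its image is Zariski-dense in $H^{\circ}$, while stabilisers lie in conjugates of $L$. By (\ref{gapeq}), $kn(2n\eta)^2 \geq \epsilon_n^2$.

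In case (b), if $L$ projects to a proper subgroup of $G$ we apply the same argument in $G$. Otherwise let $\Omega \subseteq V$ be the orbit of the fixed point from Lemma \ref{affinesubgroups}. Since $x$ is dense, $F$ fixes no point of $V$. For each line $\lambda \leq V$, put
\[ \psi(\lambda) = \Big( \sum_{0 \neq y - y' \in \lambda} \phi(y)^2 \phi(y')^2 \Big)^{1/2}. \]
The group $F$ permutes the lines through its image in $G$, and for $s \in S$,
\[ \lVert s\psi - \psi \rVert \leq \lVert s(\phi \otimes \phi) - \phi \otimes \phi \rVert \leq 2\eta. \]
No line is fixed by $G$, so (\ref{gapeq}) gives
\[ 1 - \max_y \phi(y)^2 \leq 1 - \sum_y \phi(y)^4 = \lVert \psi \rVert^2 \leq 8k\eta^2/\epsilon_n^2. \]
If the right-hand side is less than $1/10$, then $\phi(y)^2 > 9/10$ for some $y$. Some $s \in S$ moves $y$, and so $\eta > 1/2$. In either event $\eta \geq c$.
\end{proof}

\begin{propn} \label{escape}
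Let $x \in H^k$ be dense and let $W \subseteq H$ be closed, with $\dim W < g$. Then $\PP(w(x) \in W) \leq C \deg(W) e^{-cl}$.
\end{propn}

\begin{proof}
We induct on $\dim W$, starting from the empty set, and may assume that $W$ is irreducible. Write $w(x) = uv$, where $u$ and $v$ are the values at $x$ of the two halves of $w$. Let $u'$ be an independent copy of $u$. By Cauchy-Schwarz,
\[ \PP(uv \in W)^2 \leq \PP(v \in u^{-1}W \cap u'^{-1}W). \]
The stabiliser of $W$ under left translation has dimension at most $\dim W$. By Lemma \ref{subgroupescape}, $u^{-1}W = u'^{-1}W$ with probability at most $Ce^{-cl}$. When the two translates differ, their intersection has smaller dimension than $W$ and degree at most $(\deg W)^2$. So the right-hand side is at most $C (\deg W)^2 e^{-cl}$.
\end{proof}

\subsection{Interpolation}

\begin{lem} \label{interpolation}
Let $X$ be an irreducible affine variety of dimension $t$, let $a \geq 0$, and let $u,v$ be independent random variables taking finitely many values. Let $A_u, B_v \subseteq X$ be closed sets of degree at most $\Delta$, with
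\[ \dim A_u \leq a, \qquad \dim B_v \leq t - a - 1. \]
For each $(u,v)$ in some set $E$, let a point $\xi(u,v) \in A_u \cap B_v$ be given. Then for every $D \in \mathbb{N}$ there is a polynomial $f$ of degree at most $D$, not identically zero on $X$, such that
\[ \PP\big((u,v) \in E \text{ and } f(\xi(u,v)) \neq 0\big) \leq t! \, \Delta^2/D. \]
\end{lem}

\begin{proof}
We may assume that $E \neq \emptyset$, so that $t-a-1 \geq 0$. Let $M \geq 0$ be the largest integer with $M \Delta (D+1)^{t-a-1} < h_X(D)$. By (D3),
\[ M + 1 \geq (D+1)^{a+1}/(t!\,\Delta). \]
Let $v_0, \ldots, v_M$ be copies of $v$, independent of each other and of $u$. Vanishing on $B_{v_i}$ imposes at most $\Delta(D+1)^{t-a-1}$ linear conditions on polynomials of degree at most $D$. We may therefore choose such a polynomial $f$, depending only on $v_1, \ldots, v_M$, which vanishes on $B_{v_1} \cup \cdots \cup B_{v_M}$ but not on $X$.

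Fix $u$. For each $i$ with $(u,v_i) \in E$, evaluation at $\xi(u,v_i)$ is a linear functional on polynomials of degree at most $D$. Call $i$ \emph{isolated} if its functional is defined and is not in the span of the others. All these functionals lie in a space of dimension $h_{A_u}(D) \leq \Delta(D+1)^a$, which bounds the number of isolated indices. By symmetry, $0$ is isolated with probability at most
\[ \Delta(D+1)^a/(M+1) \leq t!\,\Delta^2/D. \]
If $(u,v_0) \in E$ and $f(\xi(u,v_0)) \neq 0$, then $0$ is isolated, since $f$ vanishes at all the other points. Averaging over $u$, some choice of $v_1, \ldots, v_M$ gives the required $f$.
\end{proof}

\subsection{The Induction}

For $1 \leq m \leq g$, let $(P_m)$ be the following statement. For every $n$-bounded group $H$ of dimension $g$, over any algebraically closed field, and every closed $T \subseteq H^k \times H$ with $\dim T < m$,
\[ \PP\big(w(x) = h \text{ for some dense } (x,h) \in T\big) \leq C \deg(T) e^{-cl}. \]
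Proposition \ref{escape}, applied to points, gives $(P_1)$. Our goal is $(P_g)$. We first note what $(P_m)$ says about varieties of larger dimension.

\begin{lem} \label{slicing}
Assume $(P_m)$, and let $X \subseteq H^k \times H \times H$ be closed. With probability at least $1 - C \deg(X) e^{-cl}$,
\[ \dim \{ (x,h,z) \in X : z = w(x) h \}^{\ess} \leq \dim X - m. \]
\end{lem}

\begin{proof}
Let $j = \max(\dim X - m + 1, 0)$. Let $\Lambda$ be an intersection of $j$ affine hyperplanes whose coefficients lie in $K'$ and are algebraically independent over $K$. Then $\dim(X \cap \Lambda) < m$. Let $T$ be the closure of the image of $X \cap \Lambda$ under $(x,h,z) \mapsto (x, zh^{-1})$. We have $\dim T < m$, and $\deg T \leq C \deg X$ by (D1) and (D2) applied to the graph of this map.

If the conclusion fails for $w$, the set in the statement has a component $Z$ with $\dim Z \geq j$. Then $\Lambda$ meets $Z$ in dimension $\dim Z - j \geq 0$, and meets every proper closed $K$-subset of $Z$ in smaller dimension. So $\Lambda$ contains a generic point of $Z$, which is dense by Lemma \ref{genericdense}. Its image is a dense point of $T$ on the graph of $w$. Since $T$ does not depend on $w$, we may apply $(P_m)$ over $K'$.
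\end{proof}

\begin{propn} \label{mainpropn}
The statement $(P_g)$ holds.
\end{propn}

\begin{proof}
We assume $(P_m)$ for some $m < g$, and prove $(P_{m+1})$. We may suppose that $T$ is irreducible of dimension $m$ and contains a dense point. Write $w = v^{-1}u$, where $u,v$ are independent walks of lengths $\lceil l/2 \rceil$ and $\lfloor l/2 \rfloor$. Define
\begin{align*}
A_u &= \{ (x,h,z) \in T \times H : z = u(x) \}, \\
B_v &= \{ (x,h,z) \in T \times H : z = v(x)h \}.
\end{align*}
Both are isomorphic to $T$. For closed $X \subseteq T \times H$, let $p(X)$ be the probability that $X \cap A_u \cap B_v$ contains a dense point. We claim that
\begin{equation} \label{claim}
p(X) \leq C (\deg X)^C e^{-cl}.
\end{equation}
This suffices. Indeed, the probability to be bounded is $p(T \times H)$, and since it is at most $1$ we may take $C$th roots to obtain a bound linear in $\deg T$.

We prove (\ref{claim}) by induction on $t = \dim X$, starting from the empty set. We may assume that $X$ is irreducible. Put
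\[ A'_u = (X \cap A_u)^{\ess}, \qquad B'_v = (X \cap B_v)^{\ess}. \]
By (D2), these have degree at most $\Delta = C l^C \deg X$. We first show that, for a suitable $a$,
\begin{equation} \label{unexpected}
\dim A'_u \leq a \quad \text{and} \quad \dim B'_v \leq t - a - 1
\end{equation}
outside sets of $u$ and of $v$ of probability at most $C \deg(X) e^{-cl}$.

\begin{itemize}
\item[Case 1:] $t = m + g$. Take $a = m$. Then (\ref{unexpected}) always holds, because $\dim B_v = m \leq g-1 = t-a-1$.

\item[Case 2:] $t < m + g$. Take $a = m-1$. The bound $\dim B'_v \leq t - m$ is Lemma \ref{slicing}. As $A_u$ is irreducible of dimension $m$, the bound on $A'_u$ can fail only if $A_u \subseteq X$. Let $(x,h)$ be a generic point of $T$, and let $W \subseteq H(K')$ be the fibre of $X$ above it. Then $x$ is dense, $\dim W \leq t - m < g$, and $\deg W \leq \deg X$. If $A_u \subseteq X$ then $u(x) \in W$, so Proposition \ref{escape} gives the required estimate.
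\end{itemize}

For the exceptional $u$ and $v$, redefine $A'_u$ and $B'_v$ to be empty. Let $E$ be the set of pairs for which $A'_u \cap B'_v$ contains a dense point, and let $\xi(u,v)$ be such a point. Lemma \ref{interpolation} yields a polynomial $f$ of degree at most $D$ such that $X_1 = X \cap \{f = 0\}$ has dimension less than $t$ and
\[ p(X) \leq C \deg(X) e^{-cl} + C\Delta^2/D + p(X_1). \]
We have $\deg X_1 \leq D \deg X$. Let $C_0, c_0$ be the constants in (\ref{claim}) for dimensions less than $t$, so that
\[ p(X_1) \leq C_0 (D \deg X)^{C_0} e^{-c_0 l}. \]
Take $D = \lceil e^{c_0 l/(2C_0)} \rceil$. Since $\Delta$ is polynomial in $l$, all three terms are bounded as in (\ref{claim}). The inductions on $t$ and $m$ have boundedly many steps, so the final constants depend only on $k$ and $n$.
\end{proof}

Theorem \ref{transthm} is the case of Proposition \ref{mainpropn} in which $H$ is semisimple.

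\section{Representations of Random Groups}

\subsection{The Dimension Formula} \label{dimsection}

Let $\Gamma_j$ be the group defined by the first $j$ relators, and let $R_j = \Hom(\Gamma_j,H)^{\ess}$. Constants may now also depend on $r$.

\begin{propn} \label{onestep}
Let $H$ be $n$-bounded of dimension $g$. Conditionally on any values of $w_1, \ldots, w_j$, with probability at least $1 - Ce^{-cl}$,
\[ \dim R_{j+1} \leq \dim R_j - g. \]
In particular, $\dim R_r \leq (k-r)g$ with probability at least $1 - Ce^{-cl}$.
\end{propn}

\begin{proof}
Each component of $R_{j+1}$ lies in a component of $\Hom(\Gamma_j,H)$, which then contains a dense point. Hence $R_{j+1} = \{x \in R_j : w_{j+1}(x) = 1\}^{\ess}$. By (D2), $\deg R_j \leq Cl^C$. Apply Lemma \ref{slicing} with $m = g$ and $X = R_j \times \{1\} \times \{1\}$.
\end{proof}

\begin{lem} \label{rigid}
Suppose $H$ is defined over the prime field and $H^{\circ}$ is semisimple of dimension $g$. If $\dim R_r < g$, then $\Gamma$ has no dense representation in $H$. If $\dim R_r \leq g$, then it has finitely many up to conjugacy, and none in positive characteristic.
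\end{lem}

\begin{proof}
A dense point has finite centraliser, so its orbit under conjugation by $H^{\circ}$ has dimension $g$. This orbit lies in any component of $R_r$ containing the point. If the component has dimension $g$, the orbit is open in it, so there is only one such orbit. In characteristic $p$ the component is defined over $\overline{\mathbb{F}}_p$, so an open orbit contains an $\overline{\mathbb{F}}_p$-point. Such a point has finite image, and cannot be conjugate to a dense one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimthm}]
The variety $\Hom(\Gamma,G)$ is a fibre of a morphism $G^k \rightarrow G^r$, so all its components have dimension at least $(k-r)\dim G$. Now apply Proposition \ref{onestep} and Lemma \ref{rigid}.
\end{proof}

\subsection{Smoothness} \label{smoothsection}

\begin{proof}[Proof of Theorem \ref{smooththm} (i)]
Put $s = k-r-1$ and $g = \dim G$. Suppose first that $G$ is simple. With probability at least $1 - Ce^{-cl}$, the last bound of Proposition \ref{onestep} holds for each of the groups $G \ltimes \mathfrak{g}^m$ with $1 \leq m \leq kg$. Assume that it does.

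Let $\rho$ be dense and let $m = \dim H^1(\Gamma,\mathfrak{g}) \leq kg$. Suppose for a contradiction that $m > sg$. Since $\rho(\Gamma)$ fixes no non-zero vector, the space $Z^1$ of cocycles has dimension $m+g$. Each $m$-tuple of cocycles lifts $\rho$ to a homomorphism $\Gamma \rightarrow G \ltimes \mathfrak{g}^m$. The $G$-conjugates of these lifts form an irreducible family of dimension $g + m(m+g)$.

If the classes of the cocycles form a basis of $H^1$, then no non-trivial combination of them is a coboundary. By Lemma \ref{affinesubgroups} the corresponding lift is dense. Hence
\[ g + m(m+g) \leq (s+1)(g + mg), \]
that is, $m(m - sg) \leq sg$. But the left-hand side is at least $m > sg$.

Thus $\dim H^1(\Gamma,\mathfrak{g}) \leq sg$. The same bound follows for semisimple $G$ by summing over its simple quotients. The tangent space $Z^1$ to $\Hom(\Gamma,G)$ at $\rho$ therefore has dimension at most $(k-r)g$. The local dimension is at least $(k-r)g$, so equality holds and $\rho$ is a smooth point.
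\end{proof}

\subsection{Existence} \label{existsection}

We find finite quotients of $\Gamma$ by the method of Dunfield and Thurston \cite{DuTh}, and lift them using Theorem \ref{dimthm} in positive characteristic. For a prime $p$, let $K_p$ be an algebraically closed field of infinite transcendence degree over $\mathbb{F}_p$.

\begin{lem} \label{lifting}
Let $G$ be a simply connected simple Chevalley group of dimension $g$, let $r \leq k-1$, and let $p$ be sufficiently large in terms of $G$. Suppose that Theorem \ref{dimthm} (iii) holds for $\Gamma$ over $K_p$. Then every epimorphism $\bar{x} : \Gamma \rightarrow G(\mathbb{F}_p)$ lifts to a dense representation over the ring of integers of $\overline{\mathbb{Q}}_p$.
\end{lem}

\begin{proof}
For large $p$, $\Ad \bar{x}$ is absolutely irreducible. Any representation $x$ with $\Ad x$ irreducible is dense or has finite image, since the Lie algebra of its Zariski closure is an invariant subspace.

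Let $Z$ be a component of $\Hom(\Gamma, G(K_p))$ through $\bar{x}$. We show that $\dim Z \leq (k-r)g$. A point of $Z$ which is generic over $\overline{\mathbb{F}}_p$ is $\Ad$-irreducible. If it is dense we are done. Otherwise it has finite image, so the character of $\Ad y$ is the same for all $y \in Z$. For $y$ in a non-empty open subset of $Z$, we then have $\Ad y = \gamma (\Ad \bar{x}) \gamma^{-1}$ for some $\gamma \in GL(\mathfrak{g})$. The variety $\Ad G \cap \gamma^{-1} (\Ad G) \gamma$ has bounded degree and contains $\gg p^g$ points over $\mathbb{F}_p$. By the Schwartz-Zippel bound it is all of $\Ad G$. So $\Ad y$ lies in the orbit of $\Ad \bar{x}$ under $\Aut(\Ad G)$, whence $\dim Z \leq g \leq (k-r)g$.

On the other hand, the $\mathbb{Z}$-scheme $\Hom(\Gamma,G)$ is locally cut out of $G^k$ by $rg$ equations. Its dimension at $\bar{x}$ is therefore at least $(k-r)g + 1$. So some component through $\bar{x}$ dominates $\mathrm{Spec}\,\mathbb{Z}$, and has a point $x$ over the integers of $\overline{\mathbb{Q}}_p$ which reduces to $\bar{x}$. The representation $\Ad x$ is irreducible. The image of $x$ maps onto $G(\mathbb{F}_p)$, so for large $p$ it is infinite by Jordan's Theorem. Hence $x$ is dense.
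\end{proof}

\begin{proof}[Proof of Theorem \ref{smooththm} (ii)]
First let $G$ be as in Lemma \ref{lifting}, and fix $N \in \mathbb{N}$. For large $p$, the group $Q_p = G(\mathbb{F}_p)$ is quasisimple with centre of bounded order. Its simple quotient has boundedly many outer automorphisms, and is generated by most pairs of elements \cite{LiSh}. Hence there are $m_p \gg \lvert Q_p \rvert^{k-1}$ epimorphisms $F \rightarrow Q_p$ which have distinct kernels modulo the centre.

For a finite set $P$ of large primes, the product map $F \rightarrow \prod_{p \in P} Q_p^{m_p}$ is onto modulo the centre, so is onto because the target is perfect. By Lemma \ref{models} (ii), in the limit $l \rightarrow \infty$ our epimorphisms factor through $\Gamma$ independently, with probabilities $\lvert Q_p \rvert^{-r} \gg 1/m_p$. The limiting probability that at least $N$ of those belonging to a given $p$ do so is bounded below, independently of $p$. Taking $P$ large, this happens for some $p \in P$ with limiting probability as close to $1$ as we please.

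By Theorem \ref{dimthm} and Lemma \ref{lifting}, these $N$ epimorphisms lift to dense representations over $\overline{\mathbb{Q}}_p \cong \mathbb{C}$, outside an event of probability $o(1)$. Any two of the epimorphisms map jointly onto $Q_p \times Q_p$, and $\tr \Ad$ is non-constant on $Q_p$. So the lifts have distinct adjoint characters.

For general $G$, pass to the simply connected cover and let $N$ be its number of simple factors. Choose dense representations in the factors, with distinct adjoint characters whenever two factors are isomorphic. By Goursat's Lemma for Lie algebras, their product is dense.
\end{proof}

\subsection{All Characteristics at Once} \label{allfieldssection}

We turn to Theorem \ref{finitethm}. We may take $r = k$, and may assume that fields are algebraically closed. Constants now depend on $k$ and $d$.

\begin{propn} \label{nonsoluble}
With probability at least $1 - Ce^{-cl}$, for every $K$ and every $\rho : \Gamma \rightarrow GL_d(K)$, the Zariski closure $L$ of $\rho(\Gamma)$ has soluble identity component.
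\end{propn}

Suppose that $L^{\circ}$ is not soluble, and let $G$ be the adjoint group of its quotient by the radical. Conjugation gives a dense representation of $\Gamma$ in a group $H = G \rtimes \Theta$, where $\Theta$ is a group of diagram automorphisms. These groups come from a finite list of group schemes over $\mathbb{Z}$. We fix one of them, with an embedding in $SL_n$, and must exclude dense representations in $H$ over $K_0 = \mathbb{C}$ and over all the fields $K_p$. Write $R_j^{(p)}$ for $R_j$ computed over $K_p$.

As in \cite{KoLu}, effective elimination limits the primes which can behave differently from characteristic zero.

\begin{lem} \label{badprimes}
There is a set $P_j$ of at most $Cl^C$ primes, determined by $w_1, \ldots, w_j$, such that $\dim R_j^{(p)} \leq \dim R_j^{(0)}$ for all $p \notin P_j$.
\end{lem}

\begin{proof}
We first claim that every proper closed subgroup $L$ of $H(\mathbb{C})$ is annihilated by a non-zero function on $H$ of degree at most some constant $D_0$. The indicator functions of the components of $H$ have bounded degree, so it suffices to treat $L \lneq G$. If the Lie algebra of $L$ is not an ideal, we use a matrix coefficient of $\Ad$ expressing that $L$ preserves it. Otherwise $L$ has finite image in a simple factor of $G$. By Jordan's Theorem this image is covered by boundedly many cosets of the centraliser of a non-identity element. Each coset satisfies a non-trivial linear equation in the entries of $\Ad$, and we take the product.

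For $x \in H^k$, consider the space of polynomials of degree at most $D_0$ which vanish at $u(x)$ for all words $u$ of length at most $i$. These spaces decrease with $i$, and are constant once two consecutive terms agree. So they stabilise after a bounded number of steps, in any characteristic. Let $U$ be the locus where the stable space has codimension at least $h_{H(\mathbb{C})}(D_0)$. It is a finite union of sets $\{\varphi \neq 0\}$, for certain minors $\varphi$, which are fixed integer polynomials. By the claim, every point of $U(\mathbb{C})$ is dense. For all but finitely many $p$ we have $h_{H(K_p)}(D_0) \geq h_{H(\mathbb{C})}(D_0)$, and then $U(K_p)$ contains all dense points.

It therefore suffices to show, for each $\varphi$, that the dimension of
\[ Y = \{ (x,y) : x \in \Hom(\Gamma_j,H), \; y\varphi(x) = 1 \} \]
increases modulo at most $Cl^C$ primes. The set $Y$ is defined by boundedly many integer polynomials $f_i$ in boundedly many variables, of degree at most $Cl$ and with coefficients at most $e^{Cl}$.

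Let $t = \dim Y(\mathbb{C})$, or $t = -1$ if $Y(\mathbb{C})$ is empty. For any $t+1$ coordinates, the ideal generated by the $f_i$ over $\mathbb{Q}$ contains a non-zero polynomial $\sum q_i f_i$ in those coordinates alone. In a fixed number of variables, the degree bounds for Gr\"obner bases \cite{Dube} and for ideal membership \cite{Hermann} are polynomial in the degrees of the data. So we may take $\deg q_i \leq Cl^C$. By Cramer's rule we may take the $q_i$ integral, with $\sum q_i f_i$ having a non-zero coefficient of size at most $\exp(Cl^C)$. This coefficient has at most $Cl^C$ prime factors. Modulo any other prime, the chosen coordinates remain algebraically dependent on $Y$. Taking all choices of coordinates completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonsoluble}]
We may assume that $\emptyset = P_0 \subseteq P_1 \subseteq \cdots \subseteq P_k$. The set $P_j$ is independent of $w_{j+1}$, and the constants in Proposition \ref{onestep} do not depend on the field. So with probability at least $1 - Ce^{-cl}$,
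\[ \dim R_{j+1}^{(p)} \leq \dim R_j^{(p)} - g \quad \text{for all } j < k \text{ and } p \in P_j \cup \{0\}. \]
In this event $\dim R_j^{(0)} \leq (k-j)g$ for all $j$. By Lemma \ref{rigid}, $R_k^{(0)}$ is empty, and hence so is $R_k^{(p)}$ for $p \notin P_k$.

If $p \in P_k$, let $j$ be minimal with $p \in P_j$. Then
\[ \dim R_j^{(p)} \leq \dim R_{j-1}^{(p)} \leq (k-j+1)g, \]
and each of the remaining $k-j$ relators lowers the dimension by $g$. Thus $\dim R_k^{(p)} \leq g$. By Lemma \ref{rigid} there is no dense representation over $K_p$.
\end{proof}

\subsection{Virtually Soluble Images} \label{solublesection}

Let $J$ be the larger of $d!$ and the constant in Jordan's Theorem for $GL_d(\mathbb{C})$. Let $F_*$ be the intersection of the subgroups of $F$ of index at most $J$. Let $\Gamma_*$ be its image in $\Gamma$, and put $N = [F_*,F_*]$. Let $\mathcal{S}$ be the set of isomorphism classes of irreducible complex representations of $F/N$ with finite image. Their dimensions are at most $\lvert F : F_* \rvert$. We call $\sigma \in \mathcal{S}$ \emph{bad} if it factors through $\Gamma$ and $H^1(\Gamma,\sigma) \neq 0$.

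\begin{lem} \label{solublebad}
Suppose that $\rho : \Gamma \rightarrow GL_d(K)$ has infinite image, whose Zariski closure $L$ has soluble identity component. Then some $\sigma \in \mathcal{S}$ is bad.
\end{lem}

\begin{proof}
By Shapiro's Lemma it suffices to find a complex character $\chi$ of $\Gamma_*$, of finite order, with $H^1(\Gamma_*,\chi) \neq 0$.

The group $L^{\circ}$ is triangularisable. Its diagonal characters are permuted by $L$, so each is fixed by $\rho(\Gamma_*)$. Suppose that one of them is non-trivial. By Clifford's Theorem, $L^{\circ}$ acts by this character on a composition factor of $\rho|_{\Gamma_*}$. The determinant of that factor has infinite image, so $H^1(\Gamma_*,\mathbb{C}) \neq 0$.

Otherwise $L^{\circ}$ is unipotent. Finitely generated linear torsion groups are finite, so $K$ has characteristic zero and we may take $K = \mathbb{C}$. The semisimplification of $\rho$ has finite image, in which $\Gamma_*$ has abelian image. So the composition factors of $\rho|_{\Gamma_*}$ are characters $\chi_i$ of finite order. As $\rho(\Gamma_*)$ is infinite, $\rho|_{\Gamma_*}$ is not their direct sum. Hence $H^1(\Gamma_*,\chi_i\chi_j^{-1}) \neq 0$ for some $i,j$.
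\end{proof}

Let $\sigma \in \mathcal{S}$ act on $V$, with kernel $N_{\sigma} \leq F$. Put $h = \dim H^1(F,V)$ and $M = \Hom_{\mathbb{C}}(H^1(F,V),V) \cong V^h$. Evaluation of cocycles defines a homomorphism
\[ \theta : N_{\sigma} \rightarrow M, \qquad \theta(fyf^{-1}) = \sigma(f)\theta(y) \quad (f \in F, \; y \in N_{\sigma}). \]
If all the $w_i$ lie in $N_{\sigma}$, then $H^1(\Gamma,V) = \bigcap_i \ker \theta(w_i)$. Now $1 \leq h \leq k \dim V$. So an $h \times h$ minor gives a non-zero homogeneous polynomial $\Phi$ on $M^k$, of bounded degree $h$, such that
\begin{equation} \label{minor}
\sigma \text{ is bad} \; \Longrightarrow \; w_1, \ldots, w_k \in N_{\sigma} \text{ and } \Phi(\theta(w_1), \ldots, \theta(w_k)) = 0.
\end{equation}

A proper submodule of $M$ is killed by evaluation at some non-zero class in $H^1(F,V)$. Since $H^1(F/N_{\sigma},V) = 0$, it follows that $\theta(N_{\sigma})$ spans $M$. If $\sigma$ is non-trivial on $F_*$, then the abelian group $F_*/N$ acts on $V$ by non-trivial characters. In that case $H^1(F/N,V) = 0$, and already $\theta(N)$ spans $M$.

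An individual representation is handled by sieving in a finite quotient, as in \cite{Brad}.

\begin{lem} \label{smallsigma}
For each fixed $\sigma \in \mathcal{S}$, in either model, $\PP(\sigma \text{ is bad}) \rightarrow 0$.
\end{lem}

\begin{proof}
Since $\theta(N_{\sigma})$ spans $M$, (\ref{minor}) is a non-trivial polynomial condition on the lattice $(N_{\sigma}^{\mathrm{ab}})^k$. Expanding its coefficients in a basis over $\mathbb{Q}$, we obtain a non-zero integer polynomial of degree at most $h$ which vanishes on all solutions. Modulo a large prime $p$, this polynomial vanishes on a proportion at most $h/p$ of points. Apply Lemma \ref{models} (ii) to the finite group $F/[N_{\sigma},N_{\sigma}]N_{\sigma}^p$. The upper limit of our probability is at most $2^k h/p$, and $p$ is arbitrarily large.
\end{proof}

For representations with large image we need a rate.

\begin{lem} \label{largerank}
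For every $A \in \mathbb{N}$ there exist non-trivial $y_1, \ldots, y_B \in N$ and $m_0 \in \mathbb{N}$ with the following property. If $\sigma \in \mathcal{S}$ has $\lvert \sigma(F) \rvert > m_0$ and $0 \neq \lambda \in M^*$, then some $A$ of the numbers $\lambda(\theta(y_b))$ are linearly independent over $\mathbb{Q}$.
\end{lem}

\begin{proof}
The group $N$ is the normal closure in $F$ of a finite set of commutators. Let $Y_j$ be the set of their conjugates by words of length at most $j$. Put $D = \lvert F : F_* \rvert^2$, and let the $y_b$ be the non-trivial elements of $Y_{DA+D}$. Suppose that $\sigma$ is non-trivial on $F_*$ and that the conclusion fails for $\lambda$. We must bound $\lvert \sigma(F) \rvert$.

The submodule of $M^*$ generated by $\lambda$ has dimension at most $(\dim V)^2 \leq D$. It is therefore spanned by at most $D$ translates of $\lambda$ by words of length at most $D$. Its dual $M'$ is a non-zero quotient of $M$. Let $\Lambda_j$ be the $\mathbb{Q}$-span of the image of $\theta(Y_j)$ in $M'$. Using the translates of $\lambda$ as coordinates, we see that $\dim_{\mathbb{Q}} \Lambda_j < DA$ for $j \leq DA$.

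Hence $\Lambda_j = \Lambda_{j+1}$ for some $j < DA$. This space is $F$-invariant, so it contains the image of $\theta(N)$ and spans $M'$ over $\mathbb{C}$. Thus $\sigma(F)$ embeds in $GL_{DA}(\mathbb{Q})$, whose finite subgroups have bounded order by Minkowski's Theorem.
\end{proof}

We shall use the following case of an inequality of Hal\'asz \cite{Halasz}. If a sequence of vectors $v_i \in \mathbb{R}^A$ can be partitioned into $t$ bases, and the $\varepsilon_i$ are independent and uniform in $\{0,1\}$, then
\begin{equation} \label{halasz}
\sup_{y} \PP\big(\textstyle\sum_i \varepsilon_i v_i = y\big) \ll_A t^{-A/2}.
\end{equation}

\begin{lem} \label{largesigma}
There exists $m_0$ such that the following event has probability $O(l^{-k-1})$: the group $\Gamma_*^{\mathrm{ab}}$ is finite, and some $\sigma \in \mathcal{S}$ with $\lvert \sigma(F) \rvert > m_0$ is bad.
\end{lem}

\begin{proof}
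The group $\Gamma_*$ has a presentation with boundedly many generators and relators, the latter of length at most $l$. So if $\Gamma_*^{\mathrm{ab}}$ is finite, it has order at most $Cl^C$. In that case at most $Cl^C$ members of $\mathcal{S}$ factor through $\Gamma$.

Apply Lemma \ref{largerank}, with $A$ to be chosen. Each $y_b$ is a reduced word of even length. Write $y_b^1$ for this word, and $y_b^0$ for the string $a_1a_1^{-1} \cdots a_1a_1^{-1}$ of the same length. The $2^B$ strings $y_1^{\varepsilon_1} \cdots y_B^{\varepsilon_B}$ have a common length. Cut each relator into blocks of this length, and call a block \emph{special} if it is one of these strings. Outside an event of exponentially small probability, every relator has $\gg_A l$ special blocks.

Condition on the positions of the special blocks and on all letters outside them. This determines each $w_i$ modulo $N$. It therefore determines $\Gamma_*^{\mathrm{ab}}$ and the set of $\sigma \in \mathcal{S}$ which factor through $\Gamma$. Fix such a $\sigma$ with $\lvert \sigma(F) \rvert > m_0$. Let $w_i^0$ be $w_i$ with its special blocks deleted, and let $f_{ij}$ be the part of $w_i^0$ preceding the $j$th special block. Then
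\[ \theta(w_i) = \theta(w_i^0) + \sum_{j,b} \varepsilon_{ijb} \, \sigma(f_{ij}) \theta(y_b), \]
where the $\varepsilon_{ijb}$ are independent and uniform in $\{0,1\}$. Divide the special blocks of each relator into $h$ nearly equal groups. This expresses $(\theta(w_i))_i \in M^k$ as a constant plus a sum $X_1 + \cdots + X_h$ of independent random vectors.

Let $\lambda$ be a non-zero functional on $M^k$, and choose $i$ such that its $i$th component $\lambda_i$ is non-zero. By Lemma \ref{largerank}, applied to $\lambda_i \circ \sigma(f_{ij})$, each special block of $w_i$ contributes $A$ coefficients which are independent over $\mathbb{Q}$. A suitable $\mathbb{Q}$-linear map $\mathbb{C} \rightarrow \mathbb{Q}^A$ sends each of these finitely many $A$-tuples to a basis. Conditioning on the remaining $\varepsilon$, (\ref{halasz}) shows that each $\lambda(X_t)$ takes any given value with probability $O_A(l^{-A/2})$.

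We now decouple, following Costello, Tao and Vu \cite{CTV}. Let $X'_t$ be independent copies of the $X_t$, and let $\tilde{\Phi} \neq 0$ be the multilinear form obtained by polarising $\Phi$. By $h$ applications of Cauchy-Schwarz, $\PP(\Phi = 0)^{2^h}$ is at most the probability that $\Phi$ vanishes for all $2^h$ choices between the $X_t$ and the $X'_t$. Taking the alternating sum,
\[ \PP(\Phi = 0)^{2^h} \leq \PP\big(\tilde{\Phi}(X_1 - X'_1, \ldots, X_h - X'_h) = 0\big) \ll_A l^{-A/2}. \]
For the last inequality, substitute the variables one at a time. A non-zero multilinear form can become zero only if the substituted vector lies in a hyperplane determined by the earlier ones.

Summing over $\sigma$, the conditional probability of our event is $O_A(l^{C - cA})$, where $C$ and $c$ do not depend on $A$. We take $A$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finitethm}]
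Let $m_0 \geq \lvert F : F_* \rvert$ be as in Lemma \ref{largesigma}. Only finitely many $\sigma \in \mathcal{S}$ have $\lvert \sigma(F) \rvert \leq m_0$. By Lemma \ref{smallsigma}, with probability tending to $1$ none of them is bad. They include all irreducible representations of $F/F_*$, so in this event $\Gamma_*^{\mathrm{ab}}$ is finite by Shapiro's Lemma. By Lemma \ref{largesigma} and Lemma \ref{models} (i), with probability tending to $1$ in either model no member of $\mathcal{S}$ is bad. The theorem now follows from Proposition \ref{nonsoluble} and Lemma \ref{solublebad}.
\end{proof}

\end{document}
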